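# Perturbed Allen–Cahn equations converge to forced mean curvature flow in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mugnai and Röger proved that Allen–Cahn equations with square-integrable forcing converge to forced mean curvature flow of integral varifolds in dimensions 2 and 3. We prove this in every dimension and for general double-well potentials, and we obtain integrality and a motion law under a weaker, $L^1$-type bound on the forcing. The main step is a diffuse version of Allard's integral compactness theorem, based on an integral form of Modica's inequality. We also obtain the modified De Giorgi conjecture on the Willmore functional in all dimensions, and the unconditional convergence of the Rubinstein–Sternberg equation.

## 1. Introduction

### 1.1 Setting

Throughout, $n\ge2$, $\Omega\subset\mathbb R^n$ is bounded and open, $Q=(0,T)\times\Omega$, and $\varepsilon\in(0,\frac12)$ runs through a sequence tending to $0$. The potential $W\in C^2(\mathbb R)$ satisfies
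$$W\ge0,\qquad W^{-1}(0)=\{\pm1\},\qquad W''(s)\ge k>0\ \text{ for }|s|\ge s_0,$$
with some $s_0\in(0,1)$. Put $c_0=\int_{-1}^1\sqrt{2W}$.

Call $u_\varepsilon\in W^{2,2}_{loc}(\Omega)$ *admissible* if $W'(u_\varepsilon)\in L^2_{loc}$. Its energy density, discrepancy and chemical potential are
$$e_\varepsilon=\frac\varepsilon2|\nabla u_\varepsilon|^2+\frac{W(u_\varepsilon)}\varepsilon,\qquad \xi_\varepsilon=\frac\varepsilon2|\nabla u_\varepsilon|^2-\frac{W(u_\varepsilon)}\varepsilon,\qquad w_\varepsilon=-\varepsilon\Delta u_\varepsilon+\frac{W'(u_\varepsilon)}\varepsilon .$$
Let $\mu_\varepsilon=e_\varepsilon\,dx$ and $\nu_\varepsilon=\nabla u_\varepsilon/|\nabla u_\varepsilon|$ (a fixed unit vector where $\nabla u_\varepsilon=0$). Let $V_\varepsilon$ be the varifold with weight $\mu_\varepsilon$ and planes $\nu_\varepsilon^\perp$. The stress tensor
$$S_\varepsilon=e_\varepsilon I-\varepsilon\nabla u_\varepsilon\otimes\nabla u_\varepsilon=e_\varepsilon(I-\nu_\varepsilon\otimes\nu_\varepsilon)-\xi_\varepsilon\,\nu_\varepsilon\otimes\nu_\varepsilon \tag{1.1}$$
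lies in $W^{1,1}_{loc}$ and satisfies
$$\operatorname{div}S_\varepsilon=w_\varepsilon\nabla u_\varepsilon,\qquad \operatorname{tr}S_\varepsilon=(n-1)e_\varepsilon-\xi_\varepsilon. \tag{1.2}$$

A measure is *integral* if it is $(n-1)$-rectifiable with integer multiplicity. We write $V_\mu$ for the varifold of a rectifiable measure $\mu$. It has mean curvature $H$ if $\delta V_\mu=-H\mu$. Convergence of measures is tested against compactly supported continuous functions.

We study
$$\varepsilon\partial_tu_\varepsilon=\varepsilon\Delta u_\varepsilon-\frac1\varepsilon W'(u_\varepsilon)+g_\varepsilon\quad\text{in }Q. \tag{1.3}$$
Solutions are strong solutions: $u_\varepsilon\in H^1(0,T;L^2)\cap L^2(0,T;W^{2,2}_{loc})$ and $W'(u_\varepsilon)\in L^2(0,T;L^2_{loc})$. We write $\mu_\varepsilon^t$ for the energy measure at time $t$.

Following [MR08], a family $(\mu^t)$, with $d\mu=d\mu^t\,dt$, is an *$L^2$-flow* with velocity $v\in L^2(\mu;\mathbb R^n)$ if $\mu^t$ is integral with mean curvature in $L^2(\mu^t)$ for a.e. $t$, and
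$$v\perp T_x\mu^t\ \ \mu\text{-a.e.},\qquad \Big|\int_Q(\partial_t\zeta+v\cdot\nabla\zeta)\,d\mu\Big|\le C\|\zeta\|_\infty\quad\text{for all }\zeta\in C^1_c(Q). \tag{1.4}$$

### 1.2 Previously known results

For $g_\varepsilon=0$, convergence to a Brakke flow in all dimensions is due to Ilmanen [Il], and integrality to Tonegawa [To03].

Mugnai and Röger [MR11, Theorem 3.1] consider the quartic potential on a Lipschitz domain, with Neumann conditions, bounded initial energy and $\sup_\varepsilon\int_Qg_\varepsilon^2/\varepsilon<\infty$. By the energy identity [MR11, §4.1], which holds in any dimension, these assumptions give
$$\sup_\varepsilon\Big[\sup_t\mu^t_\varepsilon(\Omega)+\int_Q\Big(\varepsilon|\partial_tu_\varepsilon|^2+\frac{g_\varepsilon^2}\varepsilon\Big)\Big]<\infty. \tag{L2}$$
For $n=2,3$ they prove convergence to an $L^2$-flow with $v=H+g$. To my knowledge this is still the best result for general forcing; see [LT] for a recent use. The higher-dimensional integrality results that I know require forcing of a special form, such as a subcritical Sobolev transport term [TT] or a specially designed volume penalization [Ta].

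The restriction $n\le3$ comes from the theorem of Röger and Schätzle [RS]. It states, for $n=2,3$, that
$$\sup_\varepsilon\int_\Omega\Big(e_\varepsilon+\frac{w_\varepsilon^2}\varepsilon\Big)<\infty \tag{1.5}$$
implies $\xi_\varepsilon\to0$ and integrality of $c_0^{-1}\lim\mu_\varepsilon$. In higher dimensions these conclusions were known for uniformly bounded $u_\varepsilon$ of bounded energy in the following cases:

- $w_\varepsilon$ is a bounded sequence of constants (Hutchinson–Tonegawa [HT]);
- $w_\varepsilon$ is bounded in $W^{1,p}$ with $p>n/2$ (Tonegawa [To05]);
- $\int(|w_\varepsilon|/\varepsilon|\nabla u_\varepsilon|)^q\,\varepsilon|\nabla u_\varepsilon|^2$ is bounded for some $q>n-1$ (Nguyen–Wang [NW]).

Condition (1.5) corresponds to $q=2$. Theorem B below reaches $q=1$, the exponent in Allard's compactness theorem, under a mild side condition.

### 1.3 New results

Our hypothesis on (1.3) is
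$$\sup_\varepsilon\Big[\sup_t\mu^t_\varepsilon(\Omega)+\int_Q\Big(\varepsilon|\partial_tu_\varepsilon|^2+|g_\varepsilon|\big(|\partial_tu_\varepsilon|+|\nabla u_\varepsilon|\big)+\varepsilon|\log\varepsilon|^2g_\varepsilon^2\Big)\Big]<\infty. \tag{L1}$$
By Cauchy–Schwarz, (L2) implies (L1). No boundary condition or $L^\infty$ bound is assumed.

**Theorem A.** *Let $n\ge2$, and let $u_\varepsilon$ solve (1.3) and satisfy (L1). Along a subsequence the following hold.*

1. *$u_\varepsilon\to u$ in $C([0,T];L^1(\Omega))$, where $|u|=1$ and $u\in BV(Q)\cap L^\infty(0,T;BV(\Omega))\cap C^{0,1/2}([0,T];L^1(\Omega))$.*
2. *For every $t\in[0,T]$, $\mu_\varepsilon^t\to\mu^t\ge\frac{c_0}2|Du(t)|$. Both $e_\varepsilon\,dx\,dt$ and $\varepsilon|\nabla u_\varepsilon|^2dx\,dt$ converge to $d\mu=d\mu^t\,dt$.*
3. *For a.e. $t$, the measure $c_0^{-1}\mu^t$ is integral, and $\int_0^T\|\delta V_{\mu^t}\|(\Omega)\,dt<\infty$.*
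4. *As measures on $Q$, $-\varepsilon\partial_tu_\varepsilon\nabla u_\varepsilon\to v\mu$ and $-g_\varepsilon\nabla u_\varepsilon\to\mathbf g$. Here $v\in L^2(\mu;\mathbb R^n)$ satisfies (1.4), and*
$$\int_Q v\cdot\eta\,d\mu=-\int_0^T\delta V_{\mu^t}(\eta(t,\cdot))\,dt+\int_Q\eta\cdot d\mathbf g\quad\text{for all }\eta\in C^1_c(Q;\mathbb R^n). \tag{1.6}$$
5. *If $\mathbf g=g\mu$ with $g\in L^2(\mu;\mathbb R^n)$, then $(c_0^{-1}\mu^t)$ is an $L^2$-flow and*
$$v=H+g\qquad\mu\text{-a.e.}$$
*This is always the case under (L2), and then $\int|g|^2d\mu\le\liminf\int_Qg_\varepsilon^2/\varepsilon$.*

In particular, **the main theorem of [MR11] holds in every dimension**. The key is the following static result.

**Theorem B.** *Let $n\ge2$, let $u_\varepsilon$ be admissible with $\mu_\varepsilon\to\mu$, and assume*
$$\sup_\varepsilon\int_\Omega\big(e_\varepsilon+|w_\varepsilon||\nabla u_\varepsilon|+\varepsilon|\log\varepsilon|^2w_\varepsilon^2\big)<\infty. \tag{1.7}$$
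*Then $\xi_\varepsilon\to0$ in $L^1_{loc}$, $c_0^{-1}\mu$ is integral, $V_\varepsilon\to V_\mu$, and $w_\varepsilon\nabla u_\varepsilon\to-\delta V_\mu$. Under the stronger assumption (1.5), $\mu$ has a mean curvature $H$ with*
$$\int|H|^2d\mu\le\liminf_{\varepsilon\to0}\int_\Omega\frac{w_\varepsilon^2}\varepsilon. \tag{1.8}$$

The weight $\varepsilon|\log\varepsilon|^2$ in (L1) and (1.7) cannot be replaced by $\varepsilon$. Indeed, for $u_\varepsilon\equiv1-\sqrt\varepsilon$ and $g_\varepsilon=w_\varepsilon$, the quantity $\varepsilon w_\varepsilon^2$ is bounded, while $\mu_\varepsilon\to\frac12W''(1)\,dx$.

The first corollary is the modified De Giorgi conjecture, proved in [RS] for $n=2,3$.

**Corollary C.** *Let $\mathcal F_\varepsilon=\int_\Omega(e_\varepsilon+w_\varepsilon^2/\varepsilon)$ on admissible functions, and $\mathcal F_\varepsilon=+\infty$ otherwise. For every $n\ge2$ and every open $E\Subset\Omega$ with $C^2$ boundary,*
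$$\big(\Gamma(L^1)\text{-}\lim\mathcal F_\varepsilon\big)(2\chi_E-1)=c_0\int_{\partial E}\big(1+|H_{\partial E}|^2\big)\,d\mathcal H^{n-1}.$$

The second concerns the Rubinstein–Sternberg equation [RSt] on $\mathbb T^n=\mathbb R^n/\mathbb Z^n$. This is (1.3) with
$$W(s)=\tfrac14(1-s^2)^2,\qquad g_\varepsilon=\lambda_\varepsilon(t)=\frac1\varepsilon\int_{\mathbb T^n}W'(u_\varepsilon)\,dx. \tag{1.9}$$
Here $\lambda_\varepsilon$ is typically of order one, so (L2) fails even for $n=2$. Convergence was known for radial solutions [BS], for smooth limit flows [CHL], and under an energy convergence assumption [LS].

**Corollary D.** *Let $n\ge2$. Let $u_\varepsilon$ be smooth solutions of (1.3), (1.9) on $[0,T]\times\mathbb T^n$, with bounded initial energies and $\int u_\varepsilon(0)=m\in(-1,1)$. Then assertions 1–4 of Theorem A hold along a subsequence, $\lambda_\varepsilon\rightharpoonup\lambda$ in $L^2(0,T)$, and $E_t=\{u(t)=1\}$ has constant volume. Moreover $(c_0^{-1}\mu^t)$ is an $L^2$-flow with*
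$$v=H+\frac{2\lambda}{c_0\vartheta}\,\nu_{E_t}\mathbf 1_{\partial^*E_t}\qquad\mu\text{-a.e.},$$
*where $\vartheta$ is the multiplicity of $c_0^{-1}\mu^t$ and $\nu_{E_t}$ is the outer normal.*

**Method.** Chen [Ch] showed in all dimensions that the positive part $\xi_\varepsilon^+$ tends to zero, without a rate. We obtain a sharp rate by putting Modica's computation [Mo] in divergence form. A covering argument then makes the monotonicity formula usable at most points, which suffices. The negative part of the discrepancy is treated as in [Il, HT, RS]. For integrality we combine one-dimensional slicing with a version of Allard's strong constancy lemma [Al86]. De Rosa and Pigati [DP] use arguments in a similar spirit for stable critical points of anisotropic energies. The passage from Theorem B to Theorem A follows the scheme of [MR08, MR11].

Besides textbook analysis we use two published results.

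- **Rectifiability** [Al72, 5.5]. An $(n-1)$-varifold with locally bounded first variation, whose weight has positive upper $(n-1)$-density almost everywhere, is rectifiable.
- **Locality** [Me], used only in Corollary C. If $\mu$ is integral with mean curvature $H\in L^1_{loc}(\mu)$ and $M$ is a $C^2$ hypersurface, then $H=H_M$ at $\mu$-a.e. point of $M$.

## 2. Estimates for a single function

In this section $u$ is admissible, we omit the index $\varepsilon$, and constants depend only on $n$ and $W$. For $\phi\in C_c^\infty(\Omega)$ put
$$R(\phi)=\int\big(\varepsilon\phi^2w^2+\varepsilon^3|\nabla u|^2|\nabla\phi|^2\big).$$
Both results below are invariant under the scaling $x\mapsto x/\varepsilon$, so we prove them for $\varepsilon=1$.

The first lemma is of a standard type (compare [HT, RS]). Let $\delta_0=(1-s_0)/2$.

**Lemma 2.1.** *For $0\le\delta\le\delta_0$,*
$$\int_{\{|u|\ge1-\delta\}}\phi^2\Big(e+\frac{W'(u)^2}\varepsilon\Big)\le C\delta\int\phi^2e+CR(\phi), \tag{2.1}$$
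$$\int\phi^2\varepsilon^3|D^2u|^2\le C\int\phi^2e+CR(\phi). \tag{2.2}$$

*Proof.* For $M>1$ let $\psi$ be the continuous function that

- vanishes on $[-s_0,s_0]$,
- is affine on each component of $\{s_0\le|s|\le1-\delta\}$,
- equals $W'$ on $\{1-\delta\le|s|\le M\}$,
- is constant on each component of $\{|s|\ge M\}$.

Since $W'$ is increasing on both components of $\{|s|\ge s_0\}$ and $W'(\pm1)=0$, we have $\psi W'\ge\psi^2$. Also $|\psi'|\le C\delta$ on $\{|s|<1-\delta\}$. Test $w=-\Delta u+W'(u)$ with $\phi^2\psi(u)$ and use Young's inequality:
$$\int\phi^2\Big(\psi'(u)|\nabla u|^2+\tfrac12\psi(u)^2\Big)\le\int\phi^2w^2+4\int|\nabla u|^2|\nabla\phi|^2 .$$
Let $M\to\infty$. As $W''\ge k$ and $W'^2\ge2kW$ on $\{|s|\ge s_0\}$, we obtain (2.1).

Next, test the identity $\operatorname{div}(D^2u\nabla u-\Delta u\nabla u)=|D^2u|^2-(\Delta u)^2$ with $\phi^2$. This gives
$$\int\phi^2|D^2u|^2\le C\int\big(\phi^2(\Delta u)^2+|\nabla u|^2|\nabla\phi|^2\big).$$
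Now (2.2) follows from $\Delta u=W'(u)-w$, the bound $W'^2\le CW$ on $[-1,1]$, and (2.1) with $\delta=0$. ∎

**Proposition 2.2 (integral Modica inequality).** *We have*
$$\int\phi^2\Big(\sqrt\varepsilon|\nabla u|-\sqrt{2W(u)/\varepsilon}\Big)_+^2\le CR(\phi), \tag{2.3}$$
$$\int\phi^2\xi^+\le C\,R(\phi)^{1/2}\Big(\int\phi^2e\Big)^{1/2}. \tag{2.4}$$

*Proof.* Let $F=W\mathbf 1_{[-1,1]}$ and $h=\sqrt{2F}$. Both $F'$ and $h$ are Lipschitz on $\mathbb R$. The restriction of $h$ to $[-1,1]$ is $C^1$, with $h'(\pm1)=\mp\sqrt{W''(\pm1)}$. Put
$$f=-\Delta u+F'(u),\qquad p=|\nabla u|,\qquad P=\tfrac12p^2-F(u),\qquad z=(p-h(u))_+,$$
and $\Lambda=\|\phi f\|_2+\|p\nabla\phi\|_2$. In Steps 1 and 2 we assume that $u$ is smooth. The set $U=\{P>0\}=\{z>0\}$ is then open, and $p>0$ on $U$.

*Step 1: the mean curvature of the level sets is controlled on $U$.* On $\{p>0\}$ define
$$\nu=\nabla u/p,\qquad\kappa=\operatorname{div}\nu,\qquad Y=(\nu\cdot\nabla)\nu-\kappa\nu .$$
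Since $Y\cdot\nu=-\kappa$, we have $|\kappa|\le|Y|$. With $\Pi=I-\nu\otimes\nu$ we have $D\nu=\Pi D^2u/p$. Hence
$$\operatorname{div}Y=\operatorname{tr}\big((D\nu)^2\big)-\kappa^2=\frac{|\Pi D^2u\,\Pi|^2}{p^2}-\kappa^2\ge-|Y|^2 .$$
The same formula for $D\nu$ gives $p^2Y=D^2u\nabla u-\Delta u\nabla u$, and therefore
$$\nabla P=p^2Y-f\nabla u .$$

For $\tau>0$ the field $(P-\tau)_+Y$, extended by zero, is locally Lipschitz. Because $F\ge0$, we have $0<P-\tau\le p^2/2$ on $\{P>\tau\}$. On this set, therefore,
$$\operatorname{div}\big((P-\tau)Y\big)=\nabla P\cdot Y+(P-\tau)\operatorname{div}Y\ge\tfrac12p^2|Y|^2-|f|\,p|Y| .$$
Testing with $\phi^2$ gives
$$\frac12\int_{\{P>\tau\}}\phi^2p^2|Y|^2\le\int_{\{P>\tau\}}|\phi|\,p|Y|\,\big(|\phi f|+p|\nabla\phi|\big).$$
Apply Cauchy–Schwarz and let $\tau\to0$:
$$\|\phi\,p\,\kappa\|_{L^2(U)}\le\|\phi\,p\,Y\|_{L^2(U)}\le2\Lambda. \tag{2.5}$$

*Step 2: a transport equation for $z$.* The set $U\cap\{|u|=1\}$ is null. On the rest of $U$, the identities $\Delta u=\partial_\nu p+p\kappa$ and $F'=hh'$ give
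$$\partial_\nu z=-h'(u)z-f-p\kappa. \tag{2.6}$$

Let $a(s)=\sinh(Ls)$ on $[-1,1]$, extended continuously by constants. For large $L$ there is $c_1>0$ such that
$$a'h-2ah'=\cosh(Ls)\big(Lh-2\tanh(Ls)h'\big)\ge c_1\quad\text{on }(-1,1).$$
Indeed, on $\{s_0\le|s|<1\}$ the function $-\operatorname{sgn}(s)h'(s)$ has a positive lower bound. On $[-s_0,s_0]$ the function $h$ has a positive lower bound and $h'$ is bounded.

The field $a(u)z^2\nu$, extended by zero outside $U$, is locally Lipschitz, because $z\le p$ and $|D\nu|\le|D^2u|/p$. By (2.6), and since $p\ge h(u)$ and $z\le p$ on $U$, almost everywhere on $U$
$$\begin{aligned}\operatorname{div}\big(a(u)z^2\nu\big)&=(a'p-2ah')z^2-2az(f+p\kappa)+az^2\kappa\\&\ge c_1z^2\mathbf 1_{\{|u|<1\}}-Cz\big(|f|+p|\kappa|\big).\end{aligned}$$
Testing with $\phi^2$ and using (2.5) gives $\int_{\{|u|<1\}}\phi^2z^2\le C\Lambda\|\phi z\|_2$. On $\{|u|\ge1\}$ we have $z=p$. By Young's inequality,
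$$\int\phi^2z^2\le C\Lambda^2+2\int\phi^2\big|\nabla(|u|-1)_+\big|^2. \tag{2.7}$$

*Step 3: conclusion.* Every term of (2.7) is continuous under $W^{2,2}_{loc}$ convergence of $u$. By mollification, (2.7) holds for all admissible $u$. Since $f=w-W'(u)\mathbf 1_{\{|u|>1\}}$, estimate (2.1) with $\delta=0$ bounds the right side of (2.7) by $CR(\phi)$. As $h\le\sqrt{2W}$, this proves (2.3). Finally, $\xi^+\le(p-\sqrt{2W(u)})_+\sqrt e$, which gives (2.4). ∎

**Remark.** Under (1.5), estimate (2.4) gives $\int_K\xi_\varepsilon^+=O(\varepsilon)$ on compact sets $K$. This rate is optimal. Let $q$ solve $q'=\sqrt{2W(q)}$ with $q(0)=0$, and take $u_\varepsilon=q((1+\varepsilon)x_1/\varepsilon)$. Then $w_\varepsilon=-(2+\varepsilon)W'(u_\varepsilon)$ and $\xi_\varepsilon=(2+\varepsilon)W(u_\varepsilon)$.

## 3. Proof of Theorem B: equipartition and rectifiability

Put $\beta_\varepsilon=|w_\varepsilon||\nabla u_\varepsilon|\,dx$. The limits in Theorem B are determined by $\mu$, so we may pass to subsequences. We assume $V_\varepsilon\to V$, $\beta_\varepsilon\to\beta$ and $\xi_\varepsilon^-\,dx\to\gamma$. Note that $\gamma\le\mu$.

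By (1.7), $R(\phi)\le C_\phi|\log\varepsilon|^{-2}$. For compact $K\subset\Omega$ and $0<\delta\le\delta_0$, Section 2 therefore gives
$$\int_K\xi_\varepsilon^+\le\frac{C_K}{|\log\varepsilon|},\qquad\int_K\varepsilon^3|D^2u_\varepsilon|^2\le C_K,\qquad\limsup_{\varepsilon\to0}\mu_\varepsilon\big(K\cap\{|u_\varepsilon|\ge1-\delta\}\big)\le C_K\delta. \tag{3.1}$$

Let $\Theta_\varepsilon(x,r)=r^{1-n}\mu_\varepsilon(B_r(x))$. Apply the divergence theorem to $y\mapsto S_\varepsilon(y)(y-x)$ on $B_r(x)$. Using (1.2) and $S_\varepsilon\le e_\varepsilon I$, we get the usual monotonicity inequality: for a.e. $r$,
$$\partial_r\Theta_\varepsilon(x,r)\ge-r^{-n}\int_{B_r(x)}\xi_\varepsilon-r^{1-n}\beta_\varepsilon(B_r(x)). \tag{3.2}$$

**Lemma 3.1.** *For $\mu$-a.e. $x$, $\ \liminf_{r\to0}r^{1-n}\mu(B_r(x))>0$.*

*Proof.* Fix a compact $K\subset\Omega$ and $0<r_0<\min\{1,\operatorname{dist}(K,\partial\Omega)\}$. Let $\varepsilon<r_0$ and $M\ge1$. Constants may depend on $K$ and $r_0$.

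*Step 1: density at scale $\varepsilon$.* Let $X_{\varepsilon,M}=\{x\in K:\Theta_\varepsilon(x,\varepsilon)<1/M\}$. Tile $\mathbb R^n$ by cubes of diameter $\varepsilon/2$. Let $\square$ be a cube meeting $X_{\varepsilon,M}$, and put $A=\square\cap\{|u_\varepsilon|<1-\delta\}$. Then
$$|A|\le C_\delta\,\varepsilon\,\mu_\varepsilon(\square)\le C_\delta\,\varepsilon^n/M .$$
With $h$ as in Section 2, the function $\sigma=\sqrt\varepsilon|\nabla u_\varepsilon|+h(u_\varepsilon)/\sqrt\varepsilon$ satisfies $e_\varepsilon\le\sigma^2$ on $A$. Hölder's inequality and the embedding $W^{1,2}(\square)\subset L^{2n/(n-1)}(\square)$ give
$$\mu_\varepsilon(A)\le C\Big(\frac{|A|}{\varepsilon^n}\Big)^{1/n}\int_\square\big(\sigma^2+\varepsilon^2|\nabla\sigma|^2\big)\le C_\delta M^{-1/n}\int_\square\big(e_\varepsilon+\varepsilon^3|D^2u_\varepsilon|^2\big).$$
Summing over these cubes and using (3.1),
$$\limsup_{\varepsilon\to0}\mu_\varepsilon(X_{\varepsilon,M})\le C\delta+C_\delta M^{-1/n}. \tag{3.3}$$

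*Step 2: larger scales.* By (3.1), the measures $\alpha_\varepsilon=\beta_\varepsilon+|\log\varepsilon|\,\xi_\varepsilon^+dx$ are locally uniformly bounded. Let $G_{\varepsilon,M}$ be the set of $x\in K\setminus X_{\varepsilon,M}$ such that
$$\alpha_\varepsilon(B_r(x))\le M\mu_\varepsilon(B_r(x))\quad\text{for all }0<r\le r_0 .$$
By the Besicovitch covering theorem, the points of $K$ that violate this inequality form a set of $\mu_\varepsilon$-measure at most $C/M$. Together with (3.3), where $\delta$ is arbitrary, this yields
$$\omega(M):=\limsup_{\varepsilon\to0}\mu_\varepsilon(K\setminus G_{\varepsilon,M})\to0\quad\text{as }M\to\infty .$$
For $x\in G_{\varepsilon,M}$, inequality (3.2) gives
$$\partial_r\Theta_\varepsilon\ge-M\Big(\frac1{r|\log\varepsilon|}+1\Big)\Theta_\varepsilon .$$
The bracket has integral at most $2$ over $(\varepsilon,r_0)$. Hence
$$\Theta_\varepsilon(x,r)\ge c_M:=M^{-1}\exp(-2M)\qquad\text{for }x\in G_{\varepsilon,M},\ \varepsilon\le r\le r_0. \tag{3.4}$$

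*Step 3: the limit.* The set
$$Z_M=\{x\in K:\mu(\overline B_r(x))\ge c_Mr^{n-1}\text{ for all }0<r\le r_0\}$$
is closed. By (3.4), it contains every accumulation point of a sequence $x_\varepsilon\in G_{\varepsilon,M}$ with $\varepsilon\to0$. So each compact subset of the open set $\operatorname{int}K\setminus Z_M$ is disjoint from $G_{\varepsilon,M}$ for small $\varepsilon$. It follows that $\mu(\operatorname{int}K\setminus Z_M)\le\omega(M)$. Let $M\to\infty$ and exhaust $\Omega$ by compact sets. ∎

**Equipartition.** By differentiation of Radon measures and Lemma 3.1, $\mu$-a.e. $x$ has the following properties:

- the lower density of $\mu$ at $x$ is positive;
- $\beta(B_\rho(x))\le C_x\,\mu(B_\rho(x))$ for small $\rho$;
- $\gamma(B_\rho(x))/\mu(B_\rho(x))\to\frac{d\gamma}{d\mu}(x)$ as $\rho\to0$.

Fix such a point and write $\Theta(r)=r^{1-n}\mu(B_r(x))$. Integrate (3.2) and let $\varepsilon\to0$, using $\xi_\varepsilon^+\to0$. For a.e. small $s<r$,
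$$\Theta(s)+\int_s^r\rho^{-n}\gamma(B_\rho(x))\,d\rho\le\Theta(r)+C_x\int_s^r\Theta(\rho)\,d\rho .$$
By Gronwall's lemma, $\Theta$ is bounded near $0$. Consequently
$$\int_0^r\frac{\gamma(B_\rho(x))}{\mu(B_\rho(x))}\,\Theta(\rho)\,\frac{d\rho}\rho<\infty .$$
Since $\liminf_{\rho\to0}\Theta(\rho)>0$, this forces $\frac{d\gamma}{d\mu}(x)=0$. As $\gamma\le\mu$, we get $\gamma=0$. Thus $\xi_\varepsilon\to0$ in $L^1_{loc}$.

**Rectifiability.** By (1.1), (1.2) and equipartition, for $\eta\in C^1_c(\Omega;\mathbb R^n)$,
$$\delta V(\eta)=\lim\int S_\varepsilon:D\eta=-\lim\int w_\varepsilon\nabla u_\varepsilon\cdot\eta. \tag{3.5}$$
Hence $\|\delta V\|\le\beta$. By Lemma 3.1 and Allard's rectifiability theorem, $\mu$ is rectifiable and $V=V_\mu$.

Equipartition also gives $\varepsilon|\nabla u_\varepsilon|^2dx\to\mu$. Under (1.5), it follows from (3.5) that
$$|\delta V(\eta)|\le\Big(\liminf\int\frac{w_\varepsilon^2}\varepsilon\Big)^{1/2}\|\eta\|_{L^2(\mu)},$$
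which proves (1.8). Only integrality remains.

## 4. Proof of Theorem B: integrality

We need the following version of Allard's strong constancy lemma [Al86].

**Lemma 4.1.** *Let $D\subset\mathbb R^d$ be a ball. Let $m_j$ be bounded in $L^1(D)$ and converge in distributions to a constant $\theta$. Suppose that $\nabla m_j=\operatorname{div}A_j+b_j$, where $A_j\to0$ in $L^1$ and $b_j$ is bounded in $L^1$. Then $m_j\to\theta$ in measure.*

*Proof.* Fix $\psi\in C_c^\infty(D)$ and put $f_j=\psi(m_j-\theta)$. On $\mathbb R^d$ we have $\nabla f_j=\operatorname{div}A_j'+b_j'$, where $A_j'=\psi A_j\to0$ in $L^1$ and $b_j'$ is bounded in $L^1$.

The operator $J_\tau=(1-\tau^2\Delta)^{-1}$ is convolution with a kernel of $L^1$ norm $1$, whose gradient has $L^1$ norm $C/\tau$. We have
$$f_j-J_\tau f_j=-\tau^2J_\tau\operatorname{div}\operatorname{div}A_j'-\tau^2J_\tau\operatorname{div}b_j' .$$
By the Mikhlin–Hörmander theorem, the operators $\tau^2J_\tau\partial_i\partial_l$ are of weak type $(1,1)$, uniformly in $\tau$. Thus, for $s>0$,
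$$\big|\{|f_j-J_\tau f_j|>s\}\big|\le\frac Cs\big(\|A_j'\|_1+\tau\|b_j'\|_1\big).$$
(One proves this first for mollifications of $f_j,A_j',b_j'$ and then passes to the $L^1$ limit.)

For fixed $\tau$, the sequence $J_\tau f_j$ is bounded in $W^{1,1}$ and tends to $0$ in distributions, hence in $L^1(D)$. Letting $j\to\infty$ and then $\tau\to0$ shows that $f_j\to0$ in measure on $D$. Since $\psi$ is arbitrary, the lemma follows. ∎

*Step 1: blow-up.* At $\mu$-a.e. $x_0$, the blow-ups of $V_\mu$ converge to a hyperplane with constant multiplicity $\theta\in(0,\infty)$, and $\beta(\overline B_r(x_0))=O(r^{n-1})$. Fix such a point. We must show that $\theta\in c_0\mathbb N$. Choose coordinates $(y,s)\in\mathbb R^{n-1}\times\mathbb R$ in which the hyperplane is $\{s=0\}$.

Let $r_j\to0$, and consider $u_j(x)=u_\varepsilon(x_0+r_jx)$ with parameter $\varepsilon_j=\varepsilon/r_j$. Under this scaling, $\int e$, $\int|\xi|$ and $\int\varepsilon w^2$ are multiplied by $r_j^{1-n}$, while $\int|w||\nabla u|$ is multiplied by $r_j^{2-n}$. Choose $\varepsilon=\varepsilon(j)$ sufficiently small. Then $\varepsilon_j\to0$, the varifolds of $u_j$ converge on $B_4$ to $\{s=0\}$ with multiplicity $\theta$, and
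$$\int_{B_3}\big(|\xi_j|+|w_j||\nabla u_j|+\varepsilon_jw_j^2\big)\to0 .$$

Let $D$ be the unit ball of $\mathbb R^{n-1}$ and $Z=D\times(-1,1)$. We have $\varepsilon_j|\nabla_yu_j|^2\le2(1-(\nu_j)_n^2)\,e_j$. Varifold convergence therefore gives
$$\int_Z\big(|\xi_j|+\varepsilon_j|\nabla_yu_j|^2\big)+\int_{Z\cap\{|s|\ge1/2\}}e_j\to0. \tag{4.1}$$
Fix $0<\delta\le\delta_0$. By Lemma 2.1, for large $j$,
$$\int_Z\varepsilon_j^3|D^2u_j|^2\le C,\qquad\int_{Z\cap\{|u_j|\ge1-\delta\}}e_j\le C\delta. \tag{4.2}$$
Here and in the rest of this section, $C$ is independent of $j$ and $\delta$.

*Step 2: most vertical lines carry energy close to $\theta$.* Take $\chi\in C_c^\infty((-1,1);[0,1])$ with $\chi=1$ on $[-\frac12,\frac12]$, and set $m_j(y)=\int\chi(s)e_j(y,s)\,ds$. Then $m_j$ is bounded in $L^1(D)$ and tends to $\theta$ in distributions.

Multiply the first $n-1$ components of $\operatorname{div}S_j=w_j\nabla u_j$ by $\chi$ and integrate in $s$. This gives $\nabla m_j=\operatorname{div}A_j+b_j$, with
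$$A_j=\int\chi\,\varepsilon_j\nabla_yu_j\otimes\nabla_yu_j\,ds,\qquad b_j=\int\big(\chi w_j-\chi'\varepsilon_j\partial_su_j\big)\nabla_yu_j\,ds .$$
By Step 1, $A_j$ and $b_j$ tend to $0$ in $L^1(D)$. By Lemma 4.1, $m_j\to\theta$ in measure.

*Step 3: choice of a line.* Apply Fubini's theorem and Chebyshev's inequality to (4.1) and (4.2). For each of the two bounds in (4.2) we discard at most one third of $D$. For (4.1) and Step 2 we discard a set of measure $o(1)$. We obtain points $y_j\in D$ such that the functions $\hat u_j(t)=u_j(y_j,\varepsilon_jt)$ are in $W^{2,2}$ on $\{|t|<1/\varepsilon_j\}$ and, with $\hat e_j=\frac12(\hat u_j')^2+W(\hat u_j)$, satisfy
$$\int\hat e_j\to\theta,\qquad\int_{\{|\varepsilon_jt|\ge1/2\}}\hat e_j\to0,\qquad\int\Big|\tfrac12(\hat u_j')^2-W(\hat u_j)\Big|\to0, \tag{4.3}$$
$$\int(\hat u_j'')^2\le C,\qquad\int_{\{|\hat u_j|\ge1-\delta\}}\hat e_j\le C\delta. \tag{4.4}$$

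*Step 4: quantization on the line.* For large $j$, we have $\hat u_j'\ne0$ wherever $|\hat u_j|\le1-\delta$. Indeed, suppose that $\hat u_j'(t_0)=0$ and $|\hat u_j(t_0)|\le1-\delta$. By (4.4), $|\hat u_j'(t)|\le C|t-t_0|^{1/2}$. Then $W(\hat u_j)-\frac12(\hat u_j')^2$ exceeds a positive constant on an interval of fixed length, both independent of $j$. For large $j$ this contradicts (4.3).

By (4.3), for large $j$ each of the two intervals $\{\frac12<\pm\varepsilon_jt<1\}$ contains a point where $|\hat u_j|>1-\delta$. Let $I_j$ be the interval between two such points. On each component of $O_j=I_j\cap\{|\hat u_j|<1-\delta\}$ the function $\hat u_j$ is strictly monotone, so it runs through all of $(-1+\delta,1-\delta)$. Hence, for some integer $N_j\ge0$,
$$\int_{O_j}|\hat u_j'|\sqrt{2W(\hat u_j)}=N_jc_\delta,\qquad c_\delta=\int_{-1+\delta}^{1-\delta}\sqrt{2W}.$$
Moreover,
$$0\le\hat e_j-|\hat u_j'|\sqrt{2W(\hat u_j)}\le\Big|\tfrac12(\hat u_j')^2-W(\hat u_j)\Big| .$$
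With (4.3) and (4.4) we obtain $\limsup_j|\theta-N_jc_\delta|\le C\delta$. Thus $\operatorname{dist}(\theta/c_\delta,\mathbb Z)\le C\delta$. Letting $\delta\to0$ gives $\theta\in c_0\mathbb N$. This completes the proof of Theorem B. ∎

## 5. Proof of Theorem A

*Step 1: the phases.* With $h$ as in Section 2, let $G(s)=-1+\frac2{c_0}\int_{-1}^sh$. Then $|G|\le1$ and $|G(s)-s|\le C\big||s|-1\big|\le C\sqrt{W(s)}$. Moreover,
$$\tfrac{c_0}2|\nabla G(u_\varepsilon)|\le e_\varepsilon,\qquad\|\partial_tG(u_\varepsilon)\|_{L^1(\Omega)}\le C\|\sqrt\varepsilon\,\partial_tu_\varepsilon\|_{L^2(\Omega)}. \tag{5.1}$$
So $G(u_\varepsilon)$ is bounded in $BV(Q)$, in $L^\infty(0,T;BV(\Omega))$ and in $C^{0,1/2}([0,T];L^1)$. Since $\sup_t\int W(u_\varepsilon)\le C\varepsilon$, BV compactness and the Arzelà–Ascoli theorem give assertion 1.

*Step 2: the energy measures.* Let $\zeta\in C^1_c([0,T]\times\Omega)$. The function $t\mapsto\int\zeta\,d\mu^t_\varepsilon$ is absolutely continuous. Using $w_\varepsilon=g_\varepsilon-\varepsilon\partial_tu_\varepsilon$, we find
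$$\frac d{dt}\int\zeta\,d\mu_\varepsilon^t=\int\Big(e_\varepsilon\partial_t\zeta-\varepsilon\partial_tu_\varepsilon\nabla u_\varepsilon\cdot\nabla\zeta+\zeta\big(g_\varepsilon\partial_tu_\varepsilon-\varepsilon|\partial_tu_\varepsilon|^2\big)\Big)dx. \tag{5.2}$$
By (L1), the right side is bounded in $L^1(0,T)$. Apply Helly's theorem to a countable dense family of time-independent $\zeta$. This gives a subsequence with $\mu^t_\varepsilon\to\mu^t$ for every $t\in[0,T]$. Dominated convergence gives $e_\varepsilon\,dx\,dt\to\mu$, and (5.1) gives $\mu^t\ge\frac{c_0}2|Du(t)|$.

*Step 3: time slices.* By (L1) and $w_\varepsilon=g_\varepsilon-\varepsilon\partial_tu_\varepsilon$, the functions
$$L_\varepsilon(t)=\int_\Omega\big(|w_\varepsilon||\nabla u_\varepsilon|+\varepsilon|\log\varepsilon|^2w_\varepsilon^2\big)\,dx$$
are bounded in $L^1(0,T)$. By Fatou's lemma, $\liminf L_\varepsilon$ is integrable. So for a.e. $t$, Theorem B applies along a subsequence depending on $t$. It shows that $c_0^{-1}\mu^t$ is integral and that $\|\delta V_{\mu^t}\|(\Omega)\le\liminf L_\varepsilon(t)$. This is assertion 3.

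The plane $T_x\mu^t$ is measurable in $(t,x)$, since it is the range of
$$\lim_{r\to0}r^{-n-1}\int_{B_r(x)}(y-x)\otimes(y-x)\,d\mu^t(y).$$
Fix a compact $K\subset\Omega$ and a compactly supported continuous function $\Phi$ of $(t,x)\in Q$ and of a hyperplane. Set
$$d_\varepsilon(t)=\int_K|\xi_\varepsilon|\,dx+\Big|\int\Phi(t,x,\nu_\varepsilon^\perp)\,d\mu^t_\varepsilon-\int\Phi(t,x,T_x\mu^t)\,d\mu^t\Big| .$$
These functions are uniformly bounded. For each $M$, Theorem B gives $d_\varepsilon\mathbf 1_{\{L_\varepsilon\le M\}}\to0$ a.e. in $(0,T)$. Also $|\{L_\varepsilon>M\}|\le C/M$. Hence $\int_0^Td_\varepsilon\,dt\to0$, that is,
$$\int_0^T\!\!\int_K|\xi_\varepsilon|\to0,\qquad\int_Q\Phi(t,x,\nu_\varepsilon^\perp)\,e_\varepsilon\to\int_Q\Phi(t,x,T_x\mu^t)\,d\mu. \tag{5.3}$$
This completes assertion 2.

*Step 4: velocity and force.* Let $a_\varepsilon$ be any bounded sequence in $L^2(Q)$. Along a subsequence, $-\sqrt\varepsilon\,a_\varepsilon\nabla u_\varepsilon$ converges to a vector measure $\mathbf a$. By Cauchy–Schwarz and (5.3), for $\eta\in C_c(Q;\mathbb R^n)$,
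$$\Big|\int\eta\cdot d\mathbf a\Big|\le\liminf\|a_\varepsilon\|_{L^2(Q)}\;\|\eta^\perp\|_{L^2(\mu)},$$
where $\eta^\perp$ is the component of $\eta$ normal to $T_x\mu^t$. By the Riesz representation theorem,
$$\mathbf a=a\mu,\qquad a\perp T_x\mu^t\ \ \mu\text{-a.e.},\qquad\|a\|_{L^2(\mu)}\le\liminf\|a_\varepsilon\|_{L^2(Q)}. \tag{5.4}$$

Taking $a_\varepsilon=\sqrt\varepsilon\,\partial_tu_\varepsilon$ defines the normal field $v$. Integrating (5.2) in time for $\zeta\in C^1_c(Q)$ and using (L1) gives (1.4). By (L1) again, $-g_\varepsilon\nabla u_\varepsilon$ converges to a measure $\mathbf g$ along a subsequence.

*Step 5: the motion law.* Multiply (1.3) by $-\nabla u_\varepsilon$ and use (1.2):
$$-\varepsilon\partial_tu_\varepsilon\nabla u_\varepsilon=\operatorname{div}S_\varepsilon-g_\varepsilon\nabla u_\varepsilon. \tag{5.5}$$
By (1.1) and (5.3), $\int_QS_\varepsilon:D\eta\to\int_0^T\delta V_{\mu^t}(\eta(t,\cdot))\,dt$. This proves (1.6), and hence assertion 4.

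Suppose that $\mathbf g=g\mu$ with $g\in L^2(\mu;\mathbb R^n)$. Test (1.6) with products $\psi(t)\eta_i(x)$, where $(\eta_i)$ is a countable dense family in $C^1_c(\Omega;\mathbb R^n)$. We obtain $\delta V_{\mu^t}=-(v-g)\mu^t$ for a.e. $t$. So $H=v-g\in L^2(\mu;\mathbb R^n)$, and $(c_0^{-1}\mu^t)$ is an $L^2$-flow.

Finally, under (L2), apply (5.4) with $a_\varepsilon=g_\varepsilon/\sqrt\varepsilon$. This gives $\mathbf g=g\mu$ with the stated bound. ∎

## 6. Proofs of the corollaries

### Proof of Corollary C

Let $u_\varepsilon\to2\chi_E-1$ in $L^1$. For the lower bound we may assume that $\mathcal F_\varepsilon(u_\varepsilon)$ has a finite limit and that $\mu_\varepsilon\to\mu$. The first inequality in (5.1) gives $\mu\ge c_0\mathcal H^{n-1}|_{\partial E}$. By Theorem B, $c_0^{-1}\mu$ is integral. By (1.8) and the locality theorem,
$$\lim\mathcal F_\varepsilon(u_\varepsilon)\ge\int(1+|H|^2)\,d\mu\ge c_0\int_{\partial E}\big(1+|H_{\partial E}|^2\big)\,d\mathcal H^{n-1}.$$

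The upper bound is due to Bellettini and Paolini [BP]; we recall the argument. Let $d$ be the signed distance to $\partial E$, positive in $E$, and let $q$ be the profile from the remark in Section 2. Let $\chi$ be a cutoff equal to $1$ near $0$, with support so small that $d$ is $C^2$ on $\{d\in\operatorname{spt}\chi\}$. Put
$$u_\varepsilon=\chi(d)\,q(d/\varepsilon)+(1-\chi(d))\operatorname{sgn}d .$$
In a fixed neighbourhood of $\partial E$ we have $e_\varepsilon=q'(d/\varepsilon)^2/\varepsilon$ and $w_\varepsilon=-q'(d/\varepsilon)\Delta d$. Elsewhere both are exponentially small in $1/\varepsilon$. Since $\int(q')^2=c_0$ and $|\Delta d|=|H_{\partial E}|$ on $\partial E$, the coarea formula gives the matching limit. ∎

### Proof of Corollary D

We verify (L1). Theorem A then applies to the periodic lifts on a large cube. Norms below are taken on $\mathbb T^n$.

By (1.9), $\int u_\varepsilon(t)=m$ for all $t$. Hence $\int\lambda_\varepsilon\partial_tu_\varepsilon\,dx=0$, and
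$$\mu^t_\varepsilon(\mathbb T^n)+\int_0^t\!\!\int\varepsilon|\partial_tu_\varepsilon|^2=\mu^0_\varepsilon(\mathbb T^n)\le C. \tag{6.1}$$

*Step 1: the multiplier.* Since $|W'|\le C(\sqrt W+W)$, we have $|\lambda_\varepsilon|\le C\varepsilon^{-1/2}$. We claim that also, for small $\varepsilon$ (compare [BS, LS]),
$$|\lambda_\varepsilon(t)|\le C\big(1+\|\sqrt\varepsilon\,\partial_tu_\varepsilon(t)\|_2\big). \tag{6.2}$$
Otherwise there are $\varepsilon_i\to0$ and times $t_i$ along which $|\lambda_\varepsilon|/(1+\|\sqrt\varepsilon\,\partial_tu_\varepsilon\|_2)\to\infty$. As in Step 1 of Section 5, a subsequence of $u_{\varepsilon_i}(t_i)$ converges in $L^1$ to some $\bar u$ with $|\bar u|=1$ and mean $m$. Dividing (5.5) by $\lambda_{\varepsilon_i}(t_i)$ and passing to the limit gives $D\bar u=0$. This contradicts $|m|<1$.

By (6.1) and (6.2), $\lambda_\varepsilon$ is bounded in $L^2(0,T)$. This controls the last term of (L1).

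*Step 2: the remaining terms of (L1).* Let $\partial$ denote $\partial_t$ or a spatial derivative. We must bound $\int_0^T|\lambda_\varepsilon|\,\|\partial u_\varepsilon\|_1\,dt$.

By (6.1), $\int_0^T\|\partial u_\varepsilon\|_2^2\,dt\le C/\varepsilon$. So there is $t_0\in(0,\varepsilon^2)$ with $\|\partial u_\varepsilon(t_0)\|_1\le C\varepsilon^{-3/2}$. Moreover,
$$\int_0^{t_0}|\lambda_\varepsilon|\,\|\partial u_\varepsilon\|_1\,dt\le C\varepsilon^{-1/2}\cdot t_0^{1/2}\cdot\varepsilon^{-1/2}\le C .$$

Write $W'(s)=2s-N(s)$ with $N(s)=3s-s^3$, so that $|N'|=6\sqrt W$. Differentiating the equation gives
$$(\partial_t-\Delta+2\varepsilon^{-2})\,\partial u_\varepsilon=\varepsilon^{-2}\,\partial\Big(N(u_\varepsilon)-\int_{\mathbb T^n}N(u_\varepsilon)\Big).$$
The heat semigroup is a contraction on $L^1$. For $t\ge t_0$, Duhamel's formula therefore yields
$$\|\partial u_\varepsilon(t)\|_1\le C\varepsilon^{-3/2}\exp\Big(-\frac{2(t-t_0)}{\varepsilon^2}\Big)+\frac2{\varepsilon^2}\int_{t_0}^t\exp\Big(-\frac{2(t-s)}{\varepsilon^2}\Big)\,\|N'(u_\varepsilon)\partial u_\varepsilon\|_1(s)\,ds .$$

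The first term, multiplied by $|\lambda_\varepsilon|\le C\varepsilon^{-1/2}$, has bounded integral. In the second term,
$$\|N'(u_\varepsilon)\partial u_\varepsilon\|_1\le C\|\sqrt\varepsilon\,\partial u_\varepsilon\|_2$$
is bounded in $L^2(0,T)$, and the convolution kernel has integral $1$. So the second term is bounded in $L^2(t_0,T)$, and its product with $|\lambda_\varepsilon|$ also has bounded integral. This proves (L1).

*Step 3: the limit force.* Pass to a subsequence with $\lambda_\varepsilon\rightharpoonup\lambda$ in $L^2(0,T)$. Since $u_\varepsilon\to u$ in $C([0,T];L^1)$, we have $|E_t|=(1+m)/2$ for all $t$, and
$$\int\eta\cdot d\mathbf g=\lim\int_0^T\lambda_\varepsilon\int u_\varepsilon\operatorname{div}\eta\,dx\,dt=\int_0^T2\lambda\int_{\partial^*E_t}\eta\cdot\nu_{E_t}\,d\mathcal H^{n-1}dt .$$
For a.e. $t$, assertions 2 and 3 of Theorem A show that $\mu^t=c_0\vartheta\,\mathcal H^{n-1}$ on $\partial^*E_t$, with $\vartheta\ge1$. Hence $\mathbf g=g\mu$ with
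$$g=\frac{2\lambda}{c_0\vartheta}\,\nu_{E_t}\mathbf 1_{\partial^*E_t}\in L^2(\mu;\mathbb R^n).$$
Assertion 5 of Theorem A completes the proof. ∎
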